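\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\swapnumbers
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Corollary}[subsection]{Corollary}
\newtheorem*{Main}{Main Theorem}
\numberwithin{equation}{subsection}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\supp}{\operatorname{supp}}
\DeclareMathOperator*{\Lim}{Lim}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Discrete series on $p$-adic reductive homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $p$-adic analogue of the theorems of Flensted-Jensen and Oshima--Matsuki is proved for an arbitrary reductive subgroup $H$ of a reductive group $G$. The discrete series of $H\backslash G$ are constructed by closed orbit integrals and classified with multiplicities, except at parameters in resonance with a less tempered part of the spectrum. An example shows that this exception is necessary.
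\end{abstract}

\maketitle

\section*{Introduction}

Let $\mathbf G$ be a connected reductive group over a non-archimedean local field $F$ of any characteristic. Let $\mathbf H$ be a smooth closed $F$-subgroup with reductive identity component, and $\chi$ a unitary character of $H=\mathbf H(F)$. We assume that $\mathbf H$ contains the split center of $\mathbf G$, so that $\chi$ prescribes a central character. Put $G=\mathbf G(F)$ and $X=H\backslash G$. The irreducible subrepresentations of $L^2(X,\chi)$ are the \emph{discrete series} of $X$. Our aim is to determine them.

For a symmetric space defined by an involution $\theta$, Kato and Takano \cite{KT} decide by exponents whether a given invariant form is square integrable. The Plancherel formula reduces to discrete series \cite{D,SV}. These results do not say what the discrete series are. Over $\mathbb R$, they were constructed by integration over closed orbits by Flensted-Jensen \cite{FJ}, and exhausted by Oshima and Matsuki \cite{OM}. Over $F$, induction from $\theta$-stable parabolic subgroups has given many examples \cite{CF,KT2,S1,S2}, and is expected to work more generally; see the introduction of \cite{M}. Complete answers are known for particular spaces, for instance \cite{BP,GG,LO}.

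To state our result, let $P=MU$ be a standard parabolic subgroup with opposite $\bar P$, and $A$ the split center of $M$. Let $\sigma$ be an irreducible essentially square integrable representation of $M$ with dominant exponent $\nu$ (see \ref{1.3}), and put $I(\sigma)=\Ind_{\bar P}^G\sigma$. Every irreducible representation of $G$ is a quotient of some $I(\sigma)$. Let $L\supset M$ be the Levi subgroup centralizing $\nu$. We call $\sigma$ \emph{regular} if Harish-Chandra's $\mu$-function for $L$ is non-zero at $\sigma$. This is automatic if $L=M$.

The group $M$ has finitely many orbits on the $A$-fixed points of $X$. The stabilizer $M_x$ of such a point carries the character $\varepsilon_x=\chi_x\delta_P^{1/2}\delta_{P_x}^{-1}$. Let $X(\sigma)$ be a set of representatives of the orbits for which $A$ acts on $\sigma$ by $\varepsilon_x$. Each $\ell\in\Hom_{M_x}(\sigma,\varepsilon_x)$ gives a $G$-morphism
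$$
T_\ell:I(\sigma)\to C^\infty(X,\chi),\qquad
T_\ell v(xg)=\int_{\bar P_x\backslash H_x}\chi_x(h)^{-1}\ell\bigl(v(hg)\bigr)\,dh .
$$
Let $\cL_x(\sigma)$ be the space of the forms $\ell=\cP_x(\cdot,u^\vee)$, $u^\vee\in\sigma^\vee$, where
$$
\cP_x(u,u^\vee)=\int_{A\backslash M_x}\ip{\sigma(h)u}{u^\vee}\,\varepsilon_x(h)^{-1}dh .
$$
If this integral diverges, it is regularized as in \ref{1.6}. Finally, in \ref{1.5} we use the characters $\delta_P^{1/2}\delta_{P_x}^{-1}$ to attach a polytope to the cuspidal support $z$ of $I(\sigma)$. We call $\sigma$ \emph{resonant} if $\nu$ lies in this polytope and is not a vertex.

\begin{Main}
Suppose that $\sigma$ is not resonant.
\begin{enumerate}
\item If $\sigma$ is not regular, no quotient of $I(\sigma)$ is in the discrete series of $X$.
\item If $\sigma$ is regular, the functions $T_\ell v$ with $\ell\in\cL_x(\sigma)$ are square integrable, and
$$
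\bigoplus_{x\in X(\sigma)}\cL_x(\sigma)\longrightarrow\Hom_G\bigl(I(\sigma),L^2(X,\chi)\bigr)
$$
is injective with dense image. It is thus bijective if either side is finite dimensional.
\end{enumerate}
Moreover, $\sigma$ is not resonant in each of the following cases.
\begin{enumerate}
\item[(a)] $\sigma$ is supercuspidal.
\item[(b)] $\kappa(\lambda)\leqq|\nu||\lambda|$ for all $F$-cocharacters $\lambda$ of $\mathbf H$. Here $\kappa(\lambda)$ is the sum of the positive weights of $\lambda$ on $\mathfrak h$, minus half the sum of those on $\mathfrak g$.
\item[(c)] $z$ is not in the Zariski closure of the set of cuspidal supports of those $\pi\in\supp L^2(X,\chi)$ whose Langlands exponent is longer than $\nu$.
\end{enumerate}
\end{Main}

See Theorem \ref{4.1} and Proposition \ref{4.2}. The space $X$ need not be symmetric, spherical or tempered. By (c), every discrete series either comes from closed orbits as in (2), or lies on the analytic continuation of a strictly less tempered part of the spectrum. By (a), the classification is complete for Langlands quotients of supercuspidal data; there the multiplicity is $\sum_x\dim\Hom_{M_x}(\sigma,\varepsilon_x)$ for regular $\sigma$ (Corollary \ref{4.3}). By (b), it is complete for the least tempered part of the spectrum of every $X$, and for all discrete series if $\kappa\leqq0$.

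We do not classify the resonant discrete series. They exist even on symmetric spaces, and need not come from closed orbits (see \ref{5.3}).

The forms $T_\ell$ are well known for symmetric spaces \cite[7.1]{O}. The function $\kappa$ is that of Benoist and Kobayashi \cite{BK}, who showed over $\mathbb R$ that $\kappa\leqq0$ characterizes temperedness. Unlike \cite{KT}, we make no estimate at infinity on $X$. We compute the matrix coefficients of $L^2(X,\chi)$ at infinity on $G$, and extract from them the point masses of the Plancherel measure.

Section 1 contains the definitions. Section 2 computes the coefficients, and Section 3 shows how to extract point masses. The main theorem is proved in Section 4, and Section 5 gives examples.

\section{Notation and definitions}

\subsection{Basic notation}\label{1.1}
Let $\varpi$ be a uniformizer of $F$ and $q$ the order of the residue field. Fix a maximal split torus $A_0$, a minimal parabolic subgroup $P_0\supset A_0$, and a special maximal compact subgroup $K_0$ in good position. Let $W$ be the Weyl group. We identify $\fa=X_*(A_0)\otimes\mathbb R$ with its dual by a $W$-invariant inner product. Let $\rho$ be half the sum of the positive roots, with multiplicities. Define $\log:A_0\to\fa$ by $\log\lambda(\varpi)=\lambda$. Let $\Lambda(g)\in\fa$ be the Cartan projection of $g$, so that $\Lambda(a)=\log a$ if $\log a$ is dominant.

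For a standard parabolic subgroup $P=MU$, let $A_M$ be the split center of $M$ and $\fa_M\subset\fa$ the corresponding subspace. An element of $\fa_M$ is \emph{strictly dominant} if it is positive on all roots in $U$. A statement holds for \emph{deep} $a\in A_M$ if it holds once $\log a$ is large enough on all these roots. Haar measures are chosen so that $dg=\delta_P(m)\,d\bar u\,dm\,du$ on $\bar UMU$.

Induction and Jacquet modules $\pi_P$ are normalized. We write $e_K$ for the idempotent of a compact open subgroup $K$, $\Xi^M$ for Harish-Chandra's function on $M$, and $\Lim_s$ for the Ces\`aro limit of a sequence.

\subsection{The representation $L^2(X,\chi)$}
Let $\cC$ be the representation compactly induced from $\chi$, with $G$ acting by right translation. Let $\cH=L^2(X,\chi)$ be its completion. For $x\in X$ choose $g$ with $x=Hg$. We put $H_x=g^{-1}Hg$, transport $\chi$ to a character $\chi_x$ of $H_x$, and write $f(xg')$ for $f(gg')$. We put $P_x=P\cap H_x$, and similarly for $\bar P,M,U,\bar U$.

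\subsection{Standard modules}\label{1.3}
The \emph{exponent} of a character $\omega$ of $A_M$, or of a representation with this central character, is the element $\nu\in\fa_M$ with $|\omega(a)|=q^{\ip{\nu}{\log a}}$. With this sign, the standard modules are induced from $\bar P$ with dominant exponent. Let
$$
J:\Ind_{\bar P}^G\tau\to\Ind_P^G\tau,\qquad Jv(g)=\int_Uv(ug)\,du .
$$
We pair $\Ind_{\bar P}^G\tau$ with $\Ind_{\bar P}^G\tau^\vee$ by integration over $U$.

We use the following parts of the Langlands classification (\cite[XI.2]{BW}, \cite{Ko}). Each irreducible $\pi$ is the image of $J$ for a unique pair $(P,\tau)$, with $\tau$ irreducible and essentially tempered of strictly dominant exponent $\nu(\pi)$. It is the unique irreducible quotient of the source and the unique irreducible submodule of the target. As $a\in A_M$ becomes deep,
\begin{equation}\label{1.3.1}
\delta_P^{-1/2}(a)\,\omega_\tau(a)^{-1}\ip{av}{v^\vee}\longrightarrow\ip{Jv(1)}{v^\vee(1)} .
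\end{equation}
The part of $\pi_P$ with exponent $\nu(\pi)$ is $\tau$. Every exponent $e$ of a Jacquet module $\pi_{P'}$ satisfies
\begin{equation}\label{1.3.2}
\ip e\lambda\leqq\ip{\nu(\pi)}\lambda\qquad(\lambda\in\fa_{M'}\text{ dominant}).
\end{equation}
If $v$ is supported in $\bar PU$, a change of variables gives \eqref{1.3.1} for every irreducible $\tau$.

\subsection{Adapted points}\label{1.4}
Let $P=MU$ and $A=A_M$. For $x\in X$, let $A_x$ be the largest subtorus of $A$ contained in $\mathbf H_x$, and $\fa_x\subset\fa_M$ the corresponding subspace. We call $x$ \emph{adapted to $P$} if $\fa_x$ contains a strictly dominant element. Then $P$ is defined by a cocharacter $\lambda$ of $\mathbf H_x$. Hence
$$
H_x\cap\bar UMU=\bar U_xM_xU_x
$$
by \cite[2.1.8]{CGP}, the group $M_x$ is reductive, and $P_x$ and $\bar P_x$ are cocompact in $H_x$. In particular $xP$, $x\bar P$ and $xM$ are closed in $X$. Conjugation by $\lambda$ shows that $\chi_x$ is trivial on $U_x$ and $\bar U_x$. We normalize measures on $H_x$ as in \ref{1.1}, and the integral over $\bar P_x\backslash H_x$ by the measure on $U_x$.

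Suppose that $x$ and $xu$ are both adapted, with $u\in U$. Then $xu\lambda(t)\to x$ as $|t|\to\infty$, so $x\in xuM$. Thus adapted points in distinct $M$-orbits have distinct $P$-orbits, and likewise distinct $\bar P$-orbits. These orbits are finite in number, since the cocharacters of a maximal split torus of $H$ define only finitely many parabolic subgroups of $G$. Let $X(P)$ be a set of representatives.

For $x\in X(P)$ put $\varepsilon_x=\chi_x\delta_P^{1/2}\delta_{P_x}^{-1}$. Let $\cC_x$ and $\cC'_x$ be the representations of $M$ compactly induced from the characters $\varepsilon_x$ and $\bar\varepsilon_x^{-1}$ of $M_x$. They are paired by $\ip\xi{\xi'}_x=\int_{M_x\backslash M}\xi\,\overline{\xi'}$. The Radon transforms
\begin{align*}
R_xf(m)&=\delta_P^{-1/2}(m)\int_{U_x\backslash U}f(xum)\,du,\\
R'_xf(m)&=\delta_P^{1/2}(m)\int_{\bar U_x\backslash\bar U}f(x\bar um)\,d\bar u
\end{align*}
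induce $M$-morphisms $\cC_P\to\cC_x$ and $\cC_{\bar P}\to\cC'_x$ on the Jacquet modules.

Let $\kappa_x\in\fa_x$ be the exponent of $\varepsilon_x|_{A_x}$. For a dominant cocharacter $\lambda$ of $A_x$ we have $\ip{\kappa_x}\lambda=\kappa(\lambda)$. Let $\eta_x$ be the dominant element of $\fa_x$ nearest to $\kappa_x$. Then
\begin{equation}\label{1.4.1}
\ip{\kappa_x}{\eta_x}=|\eta_x|^2,\qquad
\ip{\kappa_x}\lambda\leqq\ip{\eta_x}\lambda\quad(\lambda\in\fa_x\text{ dominant}).
\end{equation}

\subsection{Resonance}\label{1.5}
The Bernstein center $\mathfrak Z(G)$ is the ring of regular functions on the variety of cuspidal supports \cite{B}. It acts on $\cC_x$ through the natural map $\mathfrak Z(G)\to\mathfrak Z(M)$, and commutes with $R_x$. Let $z$ be a cuspidal support. We say that $x\in X(P)$ is \emph{linked to $z$} if every $c\in\mathfrak Z(G)$ with $c\,\cC_x=0$ vanishes at $z$.

Let $\Pi(z)$ be the convex hull of $0$ and the points $\pm w\eta_x$, where $w\in W$, $P$ is any standard parabolic subgroup, and $x\in X(P)$ is linked to $z$. This is the polytope of the Introduction.

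\subsection{Regularized periods}\label{1.6}
Let $\sigma$ be as in the Introduction and $x\in X(\sigma)$. For $\xi\in\cC_x$ and $\xi'\in\cC'_x$, the integrals
$$
\xi'\cdot u=\int_{M_x\backslash M}\overline{\xi'(m)}\,\sigma(m)u\,dm,\qquad
\xi\cdot u^\vee=\int_{M_x\backslash M}\xi(m)\,\sigma^\vee(m)u^\vee\,dm
$$
make sense in the $(M_x,\varepsilon_x)$-coinvariants of $\sigma$ and the $(M_x,\varepsilon_x^{-1})$-coinvariants of $\sigma^\vee$. They span these spaces.

Suppose that there is $c\in\mathfrak Z(G)$ with $c(z)\neq0$ such that all functions $\ip{m\xi}{\xi'}_x$ with $\xi\in c\,\cC_x$ are $O\bigl(q^{\ip\nu{\Lambda_M(m)}}\Xi^M(m)\bigr)$. Here $\Lambda_M$ is the Cartan projection of $M$. We shall see that this holds if $\sigma$ is not resonant. We then define $\cP_x$ by
\begin{equation}\label{1.6.1}
\cP_x(\xi'\cdot u,\xi\cdot u^\vee)=\frac1{c(z)}\int_{A\backslash M}\ip{m\,c\xi}{\xi'}_x\ip{\sigma(m^{-1})u}{u^\vee}\,dm .
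\end{equation}
The right side converges, and is $M$-invariant in each of the pairs $(\xi',u)$ and $(\xi,u^\vee)$. By Frobenius reciprocity it defines a bilinear form on the two spaces of coinvariants. Comparing two choices of $c$ with their product shows that $\cP_x$ does not depend on $c$. By Fubini's theorem it equals the integral in the Introduction whenever that integral converges absolutely.

\section{Asymptotic behavior of the coefficients of $L^2(X,\chi)$}

In this section we show that only adapted points contribute to the coefficients of $\cC$ at infinity. The formula is a function-theoretic counterpart of hyperbolic localization \cite{Br}. We fix $P=MU$ and $A=A_M$.

\begin{Lemma}\label{2.1}
$(1)$ Let $f,f'\in\cC$. Suppose there is no $x\in X(P)$ such that $\supp f$ meets $xP$ and $\supp f'$ meets $x\bar P$. Then $\ip{af}{f'}=0$ for deep $a\in A$.

$(2)$ For $x\in X(P)$, the function $a\mapsto\ip{a\xi}{\xi'}_x$ on $A$ has compact support modulo $A_x$.
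\end{Lemma}

\begin{proof}
(1) Otherwise there are increasingly deep $a_k$, elements $h_k\in H$, and sequences $g_k\to g$, $g'_k\to g'$ with
$$
g'_ka_k=h_kg_k,\qquad Hg\in\supp f,\qquad Hg'\in\supp f' .
$$
We pass to subsequences freely. By the Cartan decomposition of $H$, we may assume that $h_k$ lies in a maximal split torus $A_H$ of $H$. The difference $\Lambda(h_k)-\log a_k$ is bounded. So there is $\gamma\in G$ with $\gamma^{-1}A_H\gamma\subset A_0$ and $\gamma^{-1}h_k\gamma=a_kd_k$, where $d_k\to d$ in $A_0$.

Put $x=H\gamma$. The elements $\log a_k\in\fa_M$ stay at bounded distance from the subspace attached to $\gamma^{-1}A_H\gamma$. They therefore stay at bounded distance from its intersection with $\fa_M$, which lies in $\fa_x$. Hence $x$ is adapted.

Let $G$ act on $\bigwedge^{\dim U}\mathfrak g$. After rescaling, $a_k$ converges to the $A$-equivariant projection $E$ onto the line $\bigwedge^{\dim U}\bar{\mathfrak u}$. The identity $(\gamma^{-1}g'_k)a_k=a_k(d_k\gamma^{-1}g_k)$ gives $(\gamma^{-1}g')E=E(d\gamma^{-1}g)$. The stabilizers of the image and kernel of $E$ are $\bar P$ and $P$. So $Hg'\in x\bar P$ and $Hg\in xP$, a contradiction.

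(2) The support lies in $\Omega M_x\Omega$ for a compact set $\Omega\subset M$. Conjugating in $M$, we may assume that $A_0$ contains a maximal split torus $A'$ of $M_x$. By the Cartan decompositions of $M_x$ and $M$, on the support $\log a$ stays at bounded distance from the subspace attached to $A'$. This subspace meets $\fa_M$ in $\fa_x$.
\end{proof}

\begin{Proposition}\label{2.2}
For $f,f'\in\cC$ and deep $a\in A$,
$$
\ip{af}{f'}=\delta_P^{1/2}(a)\sum_{x\in X(P)}\ip{aR_xf}{R'_xf'}_x .
$$
The maps $(R_x):\cC\to\bigoplus_x\cC_x$ and $(R'_x):\cC\to\bigoplus_x\cC'_x$ are surjective.
\end{Proposition}

\begin{proof}
Write $f=f_0+\sum f_x$, where $f_0$ vanishes on all the closed sets $xP$, and $f_x$ is supported in $x\bar UP$ and vanishes on the other sets $x'P$. Decompose $f'$ similarly with respect to $\bar P$. By Lemma \ref{2.1} (1), it suffices to prove
\begin{equation}\label{2.2.1}
\ip{af}{f'}=\delta_P^{1/2}(a)\ip{aR_xf}{R'_xf'}_x
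\end{equation}
when $f(xg)=\int_{H_x}\chi_x(h)^{-1}\phi(hg)\,dh$ with $\phi\in C_c^\infty(\bar UMU)$, and $f'$ comes in the same way from $\phi'\in C_c^\infty(UM\bar U)$.

Put $\phi'^*(g)=\overline{\phi'(g^{-1})}$, and let $[g]$ be the Dirac measure at $g$. Then
$$
\ip{af}{f'}=\int_{H_x}\chi_x(h)^{-1}\bigl(\phi*[a^{-1}]*\phi'^*\bigr)(h)\,dh .
$$
By linearity we may assume that, as measures, $\phi=\bar\alpha*\beta*\alpha$ and $\phi'^*=\bar\alpha'*\beta'*\alpha'$. Here the factors are test functions on $\bar U$, $M$, $U$, and $\alpha$ and $\bar\alpha'$ have integral $1$.

For deep $a$, the set $a^{-1}(\supp\bar\alpha')a$ fixes $\phi$ on the right, and $a(\supp\alpha)a^{-1}$ fixes $\beta'*\alpha'$ on the left. Therefore
$$
\phi*[a^{-1}]*\phi'^*=\bar\alpha*\bigl(\beta*[a^{-1}]*\beta'\bigr)*\alpha' .
$$
This is supported in $\bar UMU$. With $k=\int_{\bar U_x}\bar\alpha$ and $k'=\int_{U_x}\alpha'$, we obtain
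$$
\ip{af}{f'}=kk'\int_{M_x}\bigl(\beta*[a^{-1}]*\beta'\bigr)(h)\,\bigl(\chi_x^{-1}\delta_{P_x}\delta_P^{-1}\bigr)(h)\,dh .
$$
Likewise only $\bar U_xM_xU_x$ contributes to the Radon transforms, and
\begin{align*}
R_xf(m)&=k\int_{M_x}\varepsilon_x(h)^{-1}\delta_P^{-1/2}(hm)\,\beta(hm)\,dh,\\
\overline{R'_xf'(m)}&=k'\int_{M_x}\varepsilon_x(h)\,\delta_P^{1/2}(hm)\,\beta'\bigl((hm)^{-1}\bigr)\,dh .
\end{align*}
Substitution gives \eqref{2.2.1}.

These formulas also show that $R_x$ and $R'_x$ are surjective. If $\bar\alpha$ has small support, then $f$ vanishes on $x'P$ for $x'\neq x$, and similarly for $\alpha'$ and $f'$. This proves the last assertion.
\end{proof}

Now fix a cuspidal support $z$. Choose $c\in\mathfrak Z(G)$ with $c(z)\neq0$ which annihilates $\cC_x$ for every $P$ and every $x\in X(P)$ not linked to $z$. Put
$$
V=c\,\cC,\qquad\Pi=\Pi(z),\qquad p(\lambda)=\max_{\eta\in\Pi}\ip\eta\lambda .
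$$
It will be essential that the next bound has no polynomial factor.

\begin{Proposition}\label{2.3}
For $f\in V$ and $f'\in\cC$ there is a constant $C$ such that
$$
|\ip{gf}{f'}|\leqq C\,q^{\,p(\Lambda(g))-\ip\rho{\Lambda(g)}}\qquad(g\in G).
$$
\end{Proposition}

\begin{proof}
It suffices to prove such a bound along a subsequence of any given sequence $g_k$. Let $K$ fix $f$ and $f'$. By the Cartan decomposition we may assume that $g_k\in Kg'a_kgK$, with $g,g'$ fixed and $a_k\in A_M$ increasingly deep for some $P=MU$.

Apply Proposition \ref{2.2} to $gf\in V$ and $g'^{-1}f'$. Only linked points $x$ contribute. By Lemma \ref{2.1} (2), the term of $x$ vanishes unless $a_k$ is at bounded distance from some $a'_k\in A_x$. Then $\log a'_k$ is dominant for large $k$, and the term is $O(|\varepsilon_x(a'_k)|)$. By \eqref{1.4.1} this is $O(q^{p(\log a_k)})$.
\end{proof}

For dominant $\eta$, let $\varphi_\eta$ be the positive zonal spherical function of the unramified principal series with exponent $\eta$. We recall the standard bounds
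\begin{equation}\label{2.3.1}
C^{-1}q^{\ip{\eta-\rho}{\Lambda(g)}}\leqq\varphi_\eta(g)\leqq q^{\ip\eta{\Lambda(g)}}\,\Xi^G(g).
\end{equation}
Let $\Pi_0$ be the set of dominant vertices of $\Pi$, and $\overline V$ the closure of $V$ in $\cH$. The following argument is that of Cowling, Haagerup and Howe \cite{CHH}; see also \cite{Co}.

\begin{Proposition}\label{2.4}
Every irreducible $\pi$ weakly contained in $\overline V$ satisfies $\nu(\pi)\in\Pi$. For $K\subset K_0$ it also satisfies
$$
\|\pi(e_K)\pi(g)\pi(e_K)\|\leqq[K_0:K]^2\max_{\eta\in\Pi_0}\varphi_\eta(g).
$$
\end{Proposition}

\begin{proof}
Put $\phi=e_K*[g]*e_K$, so that $0\leqq\phi\leqq[K_0:K]^2\,e_{K_0}*[g]*e_{K_0}$. Each $\varphi_\eta$ defines a character of the spherical Hecke algebra. Thus Proposition \ref{2.3} and \eqref{2.3.1} give, for $f\in V$,
$$
\ip{(\phi^**\phi)^nf}f\leqq C_f\,[K_0:K]^{4n}\sum_{\eta\in\Pi_0}\bigl(\varphi_\eta(g^{-1})\varphi_\eta(g)\bigr)^n .
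$$
Take $2n$-th roots and use $\Pi=-\Pi$. The spectral theorem gives the norm bound on $\overline V$, hence for $\pi$.

Let $L$ be the Levi subgroup in the Langlands data of $\pi$. By \eqref{1.3.1} and \eqref{2.3.1}, we have $\ip{\nu(\pi)}\lambda\leqq p(\lambda)$ for dominant $\lambda\in\fa_L$. The projection of $\fa$ to $\fa_L$ preserves dominance and does not increase $p$. So the inequality holds for all dominant $\lambda$, and hence for all $\lambda$. This means $\nu(\pi)\in\Pi$.
\end{proof}

\section{Leading terms and point masses}

We need two uniform estimates in order to take limits under a Plancherel integral. They lead to a formula for point masses (Proposition \ref{3.4}). The subgroup $H$ plays no role in this section.

\begin{Lemma}\label{3.1}
Fix $Q=LN$, a strictly dominant $\nu\in\fa_L$, and a compact open subgroup $K$. Let $\pi$ be unitary with Langlands data $(Q,\tau)$ of exponent $\nu$. For $f,f'\in\pi^K$ there are $K\cap L$-fixed vectors $v\in\tau$, $v^\vee\in\tau^\vee$ such that
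$$
\delta_Q^{-1/2}(al)\,\omega_\tau(a)^{-1}\ip{\pi(al)f}{f'}\longrightarrow\ip{\tau(l)v}{v^\vee}\qquad(l\in L)
$$
as $a\in A_L$ becomes deep, and $\|v\|\|v^\vee\|\leqq C\|f\|\|f'\|$. Here $\tau$ carries the norm of its unitary twist, and $C$ does not depend on $\pi$.
\end{Lemma}

\begin{proof}
Factor $J=i\circ e$ through $\pi$, and give all induced spaces their $L^2(K_0)$-norms. By \eqref{1.3.1}, the limit holds with $v=(if)(1)$ and with $v^\vee$ a fixed multiple of the linear form defined by $(e^*f')(1)$. It remains to bound $\|i\|\|e\|$ on $K$-fixed vectors.

The adjoint $e^*$ embeds $\pi$ in the representation induced from $\bar Q$ and the Hermitian dual of $\tau$. By uniqueness of Langlands data, this pair is $K_0$-conjugate to $(Q,\tau)$. Hence $e^*=t\,S\circ i$ with a scalar $t$ and a unitary operator $S$. Therefore
$$
\|i\|\|e\|=|t|\,\|ii^*\|=\|J\| .
$$
The integral $J$ converges locally uniformly in the inducing parameter \cite[IV.2]{W}. The possible $\tau$ are summands of members of finitely many compact families \cite[VIII.1.2]{W}. So $\|J\|$ is bounded.
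\end{proof}

Fix $P=MU$, $A=A_M$, and $b=\beta(\varpi)$ with $\beta$ a strictly dominant cocharacter of $A$. Let $\Phi=\ip{\tau(\cdot)v}{v^\vee}$ be a coefficient of a tempered representation. Its \emph{weak constant term} $\Phi^w$ is the part with unitary exponents of the coefficient of $\tau_P$ given by Casselman's pairing \cite[III.3]{W}.

\begin{Lemma}\label{3.2}
Fix $K$, and let $\tau$ run over the irreducible tempered representations, with $v,v^\vee$ fixed by $K$ and of norm at most $1$. Put $|m|=1+|\Lambda(m)|$. Then $|\Phi^w(m)|\leqq C\,\Xi^M(m)|m|^{n}$ with uniform $C,n$. For every Harish-Chandra Schwartz function $\phi$ on $M$,
$$
\int_M\bigl|(\delta_P^{-1/2}\Phi-\Phi^w)(b^sm)\,\phi(m)\bigr|\,dm\longrightarrow0\qquad(s\to\infty)
$$
uniformly in $\tau,v,v^\vee$.
\end{Lemma}

\begin{proof}
We may assume that $K$ has an Iwahori factorization. The matrices $S=\delta_P^{-1/2}(b)\tau(e_K*[b]*e_K)$ on $\tau^K$ have bounded size and norm. By \cite[VIII.1.2]{W} and the geometric lemma, the moduli of their eigenvalues lie in a fixed finite subset of $[0,1]$. Let $E$ be the spectral projection for the moduli less than $1$. Cauchy's formula gives $\|S^sE\|\leqq Cr^s$ with uniform $C$ and $r<1$.

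Given $m$, choose $s_1=O(|m|)$ such that $m_1=b^{s_1}m$ satisfies $m_1^{-1}(K\cap\bar U)m_1\subset K$. For $s\geqq0$ we have
$$
(\delta_P^{-1/2}\Phi)(b^sm_1)=\delta_P^{-1/2}(m_1)\ip{S^s\tau(e_K)\tau(m_1)v}{v^\vee},
$$
and $\Phi^w(b^sm_1)$ is obtained by inserting $1-E$. Hence
\begin{equation}\label{3.2.1}
\bigl|(\delta_P^{-1/2}\Phi-\Phi^w)(b^sm)\bigr|\leqq r^se^{C|m|}\qquad(s\geqq s_1).
\end{equation}

We also have $|\Phi|\leqq C\Xi^G$, so $|\delta_P^{-1/2}\Phi(m)|\leqq C\Xi^M(m)|m|^{n}$ by \cite[II.1.1]{W}. By \eqref{3.2.1}, $\Phi^w(b^sm)$ satisfies a bound of this shape for $s$ near a large fixed multiple of $|m|$. The sequence $\Phi^w(b^sm)$, $s\in\mathbb Z$, satisfies a linear recurrence of bounded order whose roots have modulus $1$. Going back to $s=0$ therefore costs only a power of $|m|$. This proves the first assertion.

For the second, use \eqref{3.2.1} where $|m|\leqq\epsilon s$, with $\epsilon$ small. Elsewhere use the polynomial bounds and the rapid decay of $\phi$.
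\end{proof}

\subsection{Sharp functions}\label{3.3}
Let $\sigma$ be a unitary square integrable irreducible representation of $M$, with central character $\omega$ on $A$. For a unitary unramified character $t$, put $\sigma_t=\sigma\otimes t$ and $I_t=\Ind_{\bar P}^G\sigma_t$, with intertwining operator $J(t)$.

This operator is a product of rank one operators $J_\alpha(t)$. Each $J_\alpha(t)^*J_\alpha(t)$ is a constant multiple of the scalar $\mu_\alpha(\sigma_t)^{-1}$, and $\mu_\alpha$ is regular and non-negative \cite[IV.3, V.2.1]{W}. Let $2n_\alpha$ be its order of vanishing at $\sigma$. Let $a_\alpha\in A$ be the value at $\varpi$ of a positive multiple of the coroot, and put
$$
h(t)=\prod_\alpha\bigl(1-t(a_\alpha)\bigr)^{n_\alpha},\qquad B(t)=h(t)J(t).
$$
Then $B(t)$ is regular and invertible at $t=1$. If $\mu(\sigma)\neq0$, then $h=1$. Otherwise $h(1)=0$.

Consider functions on $G$ of the form
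$$
\Phi=\int_Y\Phi_y\,dy,\qquad\Phi_y=\ip{\tau_y(\cdot)v_y}{v_y^\vee}.
$$
Here $\tau_y$ is irreducible and tempered, the vectors are fixed by one compact open subgroup, and $\|v_y\|\|v_y^\vee\|$ has an integrable majorant. We assume that the functions $y\mapsto\Phi_y(g)$ and the set $Y_\sigma=\{y\mid\tau_y\subset I_1\}$ are measurable. The integral $\Phi_\sigma$ over $Y_\sigma$ is a finite sum of coefficients of $I_1$.

We call $\Phi$ \emph{sharp} if $|\delta_P^{-1/2}\Phi|\leqq C\,\Xi^M$ on $M$, and
$$
\Phi_M(m)=\Lim_s\ \omega(b)^{-s}(\delta_P^{-1/2}\Phi)(b^sm)
$$
exists and is a finite sum of $A$-eigenfunctions. Let $\Phi_M^\omega$ be its $\omega$-component.

In a tempered $M$-module of finite length, the constituents isomorphic to $\sigma$ form a direct summand (cf.\ \cite[III.7]{W}). We call it the \emph{$\sigma$-part}, and use the same word for coefficients.

\begin{Proposition}\label{3.4}
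$(1)$ If $\mu(\sigma)=0$ and all two-sided translates of $\Phi$ are sharp, then $\Phi_\sigma=0$.

$(2)$ If $\mu(\sigma)\neq0$, then the $\sigma$-part of $(I_1)_P$ is a multiple of $\sigma$. If moreover $\Phi$ is sharp, and $\Psi$ is the $\sigma$-part of $\Phi_\sigma^w$, then
$$
\int_{A\backslash M}\bigl(\Psi-\Phi_M^\omega\bigr)(m)\,\ip{\sigma(m^{-1})u}{u^\vee}\,dm=0\qquad(u\in\sigma,\ u^\vee\in\sigma^\vee).
$$
\end{Proposition}

\begin{proof}
Let $W_\sigma$ be the stabilizer of $\sigma$ in $N_G(M)/M$. Take a small $W_\sigma$-stable neighborhood $\mathcal N$ of $t=1$, on which restriction to $A$ is injective. Let $\zeta$ be a smooth function supported in $\mathcal N$, with $0\leqq\zeta\leqq1=\zeta(1)$. Consider the Schwartz function
$$
\phi(m)=\int\zeta(t)h(t)\ip{\sigma_t(m^{-1})u}{u^\vee}\,dt .
$$
By Schur orthogonality, we can normalize $dt$ so that
$$
\sigma_t(\phi)u'=\zeta(t)h(t)\ip{u'}{u^\vee}u\qquad(t\in\mathcal N).
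$$
The function $\phi$ annihilates every tempered module of finite length which has no constituent $\sigma_t$ with $t\in\supp\zeta$.

Let $\Theta=\ip{I_t(\cdot)v}{v^\vee}$ with $t\in\mathcal N$. We claim that there are unitary isomorphisms $S_w:I_t\to I_{wt}$, independent of all the vectors, such that
\begin{multline}\label{3.4.1}
\omega(a)^{-1}\int_M\Theta^w(am)\phi(m)\,dm\\
=\sum_{w\in W_\sigma}\zeta(wt)\,(wt)(a)\,\ip{(B(wt)S_wv)(1)}{u^\vee}\,\ip u{(S_w^\vee v^\vee)(1)}
\end{multline}
for all $a\in A$. Here $S_w^\vee$ is the inverse transpose of $S_w$.

For generic $t$, the part of $(I_t)_P$ with unitary exponents is the direct sum of the Weyl conjugates of $\sigma_t$. The $\sigma_t$-part of $\Theta^w$ is $\ip{\sigma_t(m)(J(t)v)(1)}{v^\vee(1)}$ by \cite[V.1.1]{W}. The $\sigma_{wt}$-part is found by regarding $\Theta$ as a coefficient of $I_{wt}\simeq I_t$. This gives \eqref{3.4.1}. For arbitrary $t$, take generic $t_k\to t$ and a subsequence along which the unitary operators $S_w$ converge on each space of $K$-fixed vectors. The left side is continuous in $t$ by Lemma \ref{3.2} and its proof. The claim follows.

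By dominated convergence and Lemma \ref{3.2}, a sharp $\Phi$ satisfies
$$
\int_M\Phi_M\,\phi=\Lim_s\int_Y\omega(b)^{-s}\int_M\Phi_y^w(b^sm)\phi(m)\,dm\,dy .
$$
The inner integral vanishes unless $\tau_y\subset I_t$ for some $t\in\supp\zeta$. By \eqref{3.4.1} it is $O(\|v_y\|\|v_y^\vee\|)$, uniformly in $s$ and $\zeta$. So the contribution of $Y\setminus Y_\sigma$ tends to zero as $\supp\zeta$ shrinks to $1$. The contribution of $Y_\sigma$ is independent of $s$ and $\zeta$, again by \eqref{3.4.1}. Fourier inversion on $A$ evaluates the left side. With $d(\sigma)$ the formal degree, we get
\begin{equation}\label{3.4.2}
\int_M\Phi_\sigma^w\,\phi=h(1)\,d(\sigma)\int_{A\backslash M}\Phi_M^\omega(m)\ip{\sigma(m^{-1})u}{u^\vee}\,dm .
\end{equation}

(1) Let $\psi\in I_1\otimes I_1^\vee$ have coefficient $\Phi_\sigma$, and put $\psi'=\sum_w(S_w\otimes S_w^\vee)\psi$. Since $h(1)=0$, \eqref{3.4.1} and \eqref{3.4.2} say that $(B(1)\otimes1)\psi'$ vanishes at $(1,1)\in G\times G$. The same holds for all its translates. As $B(1)$ is invertible, $\psi'=0$. But the coefficient of $\psi'$ is $|W_\sigma|\Phi_\sigma$.

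(2) Here $h=1$. Formula \eqref{3.4.1} at $t=1$ shows that $A$ acts by $\omega$ on the $\sigma$-part of $(I_1)_P$. By square integrability this part is then a multiple of $\sigma$. The remaining assertion is \eqref{3.4.2}.
\end{proof}

\section{The main theorem}

We return to the notation of the Introduction. Thus $\sigma$ is essentially square integrable, with central character $\omega$ on $A$ and dominant exponent $\nu$. Let $Q=LN\supset P$ be the parabolic subgroup for which $\nu$ is strictly dominant. We may assume that $\omega$ is unitary on $A_G$, since otherwise both sides below are zero. Put
$$
\cE=\Hom_G\bigl(I(\sigma),\cH\bigr).
$$
Let $\cH_\sigma$ be the closed span of the irreducible subrepresentations of $\cH$ which are quotients of $I(\sigma)$. These quotients are the representations with Langlands data $(Q,\tau)$, where $\tau\subset\Ind_{\bar P\cap L}^L\sigma$. Each element of $\cE$ has semisimple image, contained in $\cH_\sigma$. So $\cE$ is a finite sum of Hilbert multiplicity spaces, and we give it that topology.

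\begin{Theorem}\label{4.1}
Suppose that $\sigma$ is not resonant. Then $\cP_x$ is defined for all $x\in X(\sigma)$. If $\sigma$ is not regular, then $\cE=0$. If $\sigma$ is regular, then $(\ell_x)\mapsto\sum T_{\ell_x}$ maps $\bigoplus_{x\in X(\sigma)}\cL_x(\sigma)$ injectively onto a dense subspace of $\cE$.
\end{Theorem}

\begin{proof}
Take $c$, $V$, $\Pi$ as in Section 2 for the cuspidal support $z$ of $I(\sigma)$. Since $c(z)\neq0$, we have $\cH_\sigma\subset\overline V$. Let $\mathrm{pr}$ be the orthogonal projection onto $\cH_\sigma$.

There is a strictly dominant cocharacter $\lambda$ of $A_L$ such that
\begin{equation}\label{4.1.1}
\ip\eta\lambda<\ip\nu\lambda\qquad(\eta\in\Pi\setminus\{\nu\}).
\end{equation}
Indeed, if $\nu=0$, then $\Pi=\{0\}$ because $\Pi=-\Pi$, and we take $\lambda=0$. Otherwise $\nu$ lies outside the convex hull of the vertices of $\Pi$ not in $W\nu$. This hull is $W$-stable, so a dominant $\lambda$ separates $\nu$ from it. Project $\lambda$ to $\fa_L$, perturb it to a rational strictly dominant element, and rescale. Then $\nu$ is also the only point of $W\nu$ at which $\lambda$ is maximal, and \eqref{4.1.1} follows.

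Choose a strictly dominant cocharacter $\beta$ of $A$ which lies in no proper subspace $\fa_x\subsetneq\fa_M$, $x\in X(P)$. Put $a=\lambda(\varpi)$ and $b=\beta(\varpi)$. Fix $f\in V$ and $f'\in\cC$. We compute in two ways the function
$$
\Phi(l)=\Lim_s\ \omega(a)^{-s}\delta_Q^{-1/2}(a^sl)\ip{a^slf}{f'}\qquad(l\in L).
$$

\emph{Step 1: the spectral expression.}
Decompose $\overline V=\int_Y\pi_y\,dy$ into irreducibles. Let $f_y$ and $f'_y$ be the components of $f$ and of the projection of $f'$ to $\overline V$. For $\eta\in\Pi_0$ we have
$$
\varphi_\eta(a^s)=O\bigl(\delta_Q^{1/2}(a^s)|\omega(a)|^s\bigr).
$$
This follows from \eqref{2.3.1} and \eqref{4.1.1} if $\eta\neq\nu$, and from \eqref{1.3.1} if $\eta=\nu$. By Proposition \ref{2.4}, we may therefore take the limit under the integral.

Moreover $\nu(\pi_y)\in\Pi$ almost everywhere. If $\nu(\pi_y)\neq\nu$, the limit at $y$ is zero by \eqref{1.3.2} and \eqref{4.1.1}. If $\nu(\pi_y)=\nu$, Lemma \ref{3.1} applies. Hence $\Phi$ exists, and
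$$
\Phi(l)=\int_{Y'}\ip{\tau_y(l)v_y}{v_y^\vee}\,dy,\qquad\|v_y\|\|v_y^\vee\|\leqq C\|f_y\|\|f'_y\| .
$$
Here $Y'$ is the set of $y$ for which $\pi_y$ has Langlands data $(Q,\tau_y)$ of exponent $\nu$, with $\omega_{\tau_y}(a)=\omega(a)$.

After twisting by the positive character of $L$ with exponent $-\nu$, we are in the setting of \ref{3.3} for $L$ and $P\cap L$. We leave this twist implicit. The function $\Phi_\sigma$ is the leading term, in the sense of Lemma \ref{3.1}, of $\ip{g\,\mathrm{pr}f}{f'}$.

\emph{Step 2: the geometric expression.}
For $m\in M$, the element $\Lambda(a^sm)$ is the dominant conjugate of $\lambda_s=s\lambda+\Lambda_M(m)$. So $\ip\rho{\Lambda(a^sm)}\geqq\ip\rho{\lambda_s}$. By \eqref{4.1.1}, $p(\lambda_s)\leqq\ip\nu{\lambda_s}$ for large $s$. Proposition \ref{2.3} now gives
\begin{equation}\label{4.1.2}
\bigl|\delta_{P\cap L}^{-1/2}\Phi(m)\bigr|\leqq C\,q^{\ip\nu{\Lambda_M(m)}}\,\Xi^M(m).
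\end{equation}
For fixed $m$ and large $r$, Proposition \ref{2.2} gives
$$
(\delta_{P\cap L}^{-1/2}\Phi)(b^rm)=\Lim_s\ \omega(a)^{-s}\sum_{x\in X(P)}\ip{a^sb^rmR_xf}{R'_xf'}_x .
$$
By the surjectivity in that proposition, each term equals the whole sum for another choice of $f'$. So each term has a limit in $s$, and this limit satisfies \eqref{4.1.2}.

By Lemma \ref{2.1} (2), the limit is zero unless $\lambda\in\fa_x$. If $\lambda\in\fa_x$, it is zero for large $r$ unless $\beta\in\fa_x$, that is, unless $A_x=A$. The remaining terms are $A$-eigenfunctions with characters $\varepsilon_x$. It follows that $\Phi$ is sharp, and
\begin{equation}\label{4.1.3}
\Phi_M^\omega(m)=\sum_{x\in X(\sigma)}\ip{mR_xf}{R'_xf'}_x .
\end{equation}
The bound \eqref{4.1.2} for a single term is the hypothesis of \ref{1.6}. So $\cP_x$ is defined.

\emph{Step 3: the case where $\sigma$ is not regular.}
Up to scalars, the translates of $\Phi$ under $L\times L$ come from translates of $f$ and $f'$. So they are sharp, and $\Phi_\sigma=0$ by Proposition \ref{3.4} (1). This holds for all $f$ and $f'$. Now $\mathrm{pr}\,V$ is dense in $\cH_\sigma$, and the leading term of a Langlands quotient is not identically zero. Hence $\cH_\sigma=0$.

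\emph{Step 4: the regular case.}
Let $\cH_\sigma^\infty$ be the space of smooth vectors of $\cH_\sigma$. By Proposition \ref{3.4} (2) and second adjointness, the $\sigma$-part of $(\cH_\sigma^\infty)_P$ is $\sigma\otimes\cE$. Here $u\otimes T$ is the class of $Tv$, for any $v\in I(\sigma)$ supported in $\bar PU$ with $\int_Uv=u$.

Define $T^*f'\in I(\sigma)^\vee$ by $\ip{Tv}{f'}=\ip v{T^*f'}$. By \eqref{1.3.1}, Casselman's pairing of $u\otimes T$ with $f'$ is $\ip u{(T^*f')(1)}$. The definition of $T^*$ applies to any $G$-morphism $T:I(\sigma)\to C^\infty(X,\chi)$, and such a $T$ is determined by the map $f'\mapsto(T^*f')(1)$. Unfolding gives
$$
\ip{T_\ell v}{f'}=\int_{\bar P_x\backslash G}\ell\bigl(v(g)\bigr)\overline{f'(xg)}\,dg .
$$
Writing $g=\bar umn$ with $n\in U$, we find
\begin{equation}\label{4.1.4}
\ip u{(T_\ell^*f')(1)}=\ell(R'_xf'\cdot u).
\end{equation}

Let $T(f,u^\vee)\in\cE$ be the contraction with $u^\vee$ of the image of $\mathrm{pr}f$ in $\sigma\otimes\cE$. Proposition \ref{3.4} (2), Schur orthogonality, \eqref{4.1.3} and \eqref{1.6.1} give
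$$
\ip u{(T(f,u^\vee)^*f')(1)}=d(\sigma)\sum_{x\in X(\sigma)}\cP_x(R'_xf'\cdot u,\,R_xf\cdot u^\vee).
$$
Comparison with \eqref{4.1.4} yields an explicit formula for the projection:
$$
T(f,u^\vee)=d(\sigma)\sum_{x\in X(\sigma)}T_{\ell_x},\qquad\ell_x=\cP_x(\,\cdot\,,R_xf\cdot u^\vee).
$$

Let $f\in V$ and $u^\vee$ vary. The left sides span a dense subspace of $\cE$, because $\mathrm{pr}\,V$ is dense in $\cH_\sigma$. The families $(\ell_x)$ span $\bigoplus\cL_x(\sigma)$, because $(R_x)$ is surjective and $c(z)\neq0$. Finally, injectivity follows from \eqref{4.1.4} and the surjectivity of $(R'_x)$.
\end{proof}

\begin{Proposition}\label{4.2}
In each of the cases {\rm(a), (b), (c)} of the Main Theorem, $\sigma$ is not resonant.
\end{Proposition}

\begin{proof}
A point of a Euclidean sphere is an extreme point of the ball. So it suffices to show that no $x\in X(P')$ with $|\eta_x|>|\nu|$ is linked to $z$, for any $P'=M'U'$. For such an $x$, \eqref{1.4.1} gives a strictly dominant cocharacter $\lambda$ of $A_x$ with
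$$
\kappa(\lambda)>|\nu||\lambda| .
$$
In case (b) this is impossible. In the other cases put $a=\lambda(\varpi)$. It acts on $\cC_x$ by the scalar $\gamma=\varepsilon_x(a)$, and $|\gamma|=q^{\kappa(\lambda)}$.

(a) On the Bernstein component of $z$, define
$$
c(M,\sigma')=\prod_{w\in W,\ wMw^{-1}\subset M'}\bigl(\omega_{w\sigma'}(a)-\gamma\bigr),
$$
and extend $c$ by zero. This is an element of $\mathfrak Z(G)$. Its image in $\mathfrak Z(M')$ is divisible by $a-\gamma$, so $c\,\cC_x=0$. Also $c(z)\neq0$, since $|\omega_{w\sigma}(a)|\leqq q^{|\nu||\lambda|}<|\gamma|$.

(c) Choose $c$ with $c(z)\neq0$ which kills every $\pi\in\supp\cH$ with $|\nu(\pi)|>|\nu|$. Let $K$ be small with an Iwahori factorization. For the other $\pi\in\supp\cH$, the matrices $\delta_{P'}^{-1/2}(a)\pi(e_K*[a]*e_K)$ have bounded size and norm. By \eqref{1.3.2}, their spectral radius is at most $q^{|\nu||\lambda|}$. Hence
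$$
\delta_{P'}^{-1/2}(a^s)\ip{a^scf}{f'}=O\bigl(s^nq^{s|\nu||\lambda|}\bigr)
$$
for some $n$. Take $f'$ with $R'_{x'}f'=0$ for $x'\neq x$. By Proposition \ref{2.2}, the left side is $\gamma^s\ip{cR_xf}{R'_xf'}_x$ for large $s$. So this pairing vanishes, and $c\,\cC_x=0$.
\end{proof}

\begin{Corollary}\label{4.3}
Let $\sigma$ be supercuspidal with dominant exponent. If $\sigma$ is not regular, then $\cE=0$. If it is regular, then
$$
\dim\Hom_G\bigl(I(\sigma),L^2(X,\chi)\bigr)=\sum_{x\in X(\sigma)}\dim\Hom_{M_x}(\sigma,\varepsilon_x)
$$
in $\{0,1,\dots,\infty\}$. In particular, if $\nu$ is strictly dominant and the right side is non-zero, the Langlands quotient of $I(\sigma)$ is unitary.
\end{Corollary}

\begin{proof}
The $M\times M$-module $\sigma\otimes\sigma^\vee$ is a direct summand of the space of smooth $\omega$-equivariant functions on $M$ with compact support modulo $A$. Integration over $A\backslash M_x$ against $\varepsilon_x^{-1}$ is injective on the $(M_x,\varepsilon_x)$-coinvariants of that space. So $\cP_x(u,\cdot)=0$ only if $u$ vanishes in the coinvariants of $\sigma$. Thus $\dim\cL_x(\sigma)$ is the dimension of these coinvariants. Now apply Theorem \ref{4.1} and Proposition \ref{4.2}.
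\end{proof}

\section{Examples of discrete series}

We give two non-tempered applications, the second of them non-spherical. We then show that the resonant case must be excluded.

\subsection{The space $\mathrm{GSp}_{2n}(F)\backslash\mathrm{GL}_{2n}(F)$}
Let $M=\mathrm{GL}_n\times\mathrm{GL}_n$ and $\nu=(\frac12,\dots,\frac12,-\frac12,\dots,-\frac12)$. For $\lambda=(\lambda_1,\dots,\lambda_n,-\lambda_n,\dots,-\lambda_1)$ we have $\kappa(\lambda)=\sum|\lambda_i|\leqq|\nu||\lambda|$. So case (b) applies.

There is one $M$-orbit of $A$-fixed points, with $M_x\simeq\mathrm{GL}_n\times\mathrm{GL}_1$. Let $\sigma$ be the twist of $\sigma_0\otimes\sigma_0$ with exponent $\nu$, where $\sigma_0$ is square integrable. Let $\chi$ be the central character of $\sigma_0$ composed with the similitude factor. Then $\cP_x$ is Schur's integral, which has rank one. Hence the Speh representation attached to $\sigma_0$ occurs exactly once in the discrete spectrum. This recovers the example \cite[5.2]{KT} and its generalization in \cite{S2,LO}.

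\subsection{The space $\mathrm{Sp}_{2k+2j}(F)\backslash\mathrm{Sp}_{4k+2j}(F)$}
Let $k\geqq1$, $j\geqq0$ and $\chi=1$. For $\lambda_1\geqq\dots\geqq\lambda_{k+j}\geqq0$ we have $\kappa(\lambda)=\sum(j+1-i)\lambda_i$. So case (b) applies to $\nu=(j,\dots,1,0,\dots,0)$.

For $M=\mathrm{GL}_1^j\times\mathrm{Sp}_{4k}$ there is one orbit of $A$-fixed points, with $M_x=\mathrm{GL}_1^j\times\mathrm{Sp}_{2k}$. Let $\sigma_0$ be a square integrable representation of $\mathrm{Sp}_{4k}(F)$. Its coefficients are integrable over $\mathrm{Sp}_{2k}(F)$, since $\kappa\leqq0$ for $j=0$. By Theorem \ref{4.1}, the multiplicity in the discrete spectrum of the Langlands quotient of
$$
|\cdot|^j\times\dots\times|\cdot|\rtimes\sigma_0
$$
is the rank of the form $\int_{\mathrm{Sp}_{2k}(F)}\ip{\sigma_0(h)u}{u^\vee}\,dh$. In particular it does not depend on $j$.

\subsection{A resonant discrete series}\label{5.3}
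Let $q$ be odd, and let $G$ be the special orthogonal group of a split quadratic space of dimension $5$. Choose an anisotropic vector $e$ such that $e^\perp$ has Witt index $1$. The stabilizer $H\simeq\mathrm O(e^\perp)$ of $Fe$ is a symmetric subgroup. Let $P$ be the stabilizer of an isotropic plane, and $\sigma$ the Steinberg representation of $M=\mathrm{GL}_2(F)$. Then $I(\sigma)\simeq\Ind_P^G\sigma$.

The only anisotropic line fixed by $A$ has split orthogonal complement. So $A$ has no fixed point in $X$, and $X(\sigma)=\emptyset$.

Every isotropic plane is spanned by an isotropic vector $e_1\in e^\perp$ and a vector $e+w$ with $w\in e^\perp$. By Witt's theorem, $H$ is transitive on $P\backslash G$. In this basis $P\cap H$ acts by matrices $\left(\begin{smallmatrix}t&*\\0&\pm1\end{smallmatrix}\right)$, with $\delta_P^{1/2}=|t|$ and $\delta_{P\cap H}=|t|^2$. Therefore
$$
\Hom_H\bigl(I(\sigma),\mathbb C\bigr)=\Hom_{P\cap H}(\sigma,|t|).
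$$
This is non-zero, since the unnormalized Jacquet module of $\sigma$ is the modulus character of the Borel subgroup.

The proper $\theta$-split parabolic subgroups are stabilizers of isotropic lines. By the geometric lemma, the only character of $\mathrm{GL}_1$ occurring in the corresponding Jacquet module of $I(\sigma)$ is $|\cdot|^{1/2}$. By \cite[Proposition 4.3]{KT}, every invariant form on $I(\sigma)$ is square integrable. Thus $\cE\neq0$ although $X(\sigma)=\emptyset$. So $\sigma$ is resonant, and the conclusion of Theorem \ref{4.1} fails for it.

\end{document}
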